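\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\MM}{\mathbb M}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\sa}{\mathsf a}\newcommand{\sfb}{\mathsf b}\newcommand{\sff}{\mathsf f}
\newcommand{\fm}{\mathfrak m}\newcommand{\rd}{\mathrm d}\newcommand{\1}{\mathbf 1}

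\title[Kawasaki dynamics with phase coexistence]{Fick's law and the Stefan problem for a boundary driven Kawasaki dynamics with phase coexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Kawasaki dynamics of a finite-range lattice gas between two particle reservoirs. No gradient condition is imposed, and phase transitions are allowed. We assume only that, for almost every chemical potential, the Gibbs measure is unique and the Glauber dynamics has a uniform spectral gap. This holds for the two-dimensional Ising model at every temperature. Starting from local equilibrium, the density converges to the solution of a degenerate diffusion equation, which is a Stefan problem below the critical temperature. In the stationary state Fick's law holds with the Green--Kubo conductivity, and coexisting phases are separated by a flat interface. The main step is a characterization of closed forms that uses no spectral gap for the conservative dynamics.
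\end{abstract}

\maketitle

\section{Introduction}

The entropy method of Guo, Papanicolaou and Varadhan \cite{GPV}, together with the non-gradient method of Varadhan and Quastel \cite{V,Q92}, reduces the derivation of a diffusion equation to estimates in equilibrium. The basic interacting model is the Kawasaki dynamics of a lattice gas. Its hydrodynamic limit on the torus was obtained by Varadhan and Yau \cite{VY}, under a mixing condition imposed at all densities. That condition excludes phase transitions, and in particular the Ising model below its critical temperature.

\subsection*{Diffusion and phase coexistence}
At low temperature the diffusion coefficient is expected to vanish on the interval of densities where two phases coexist, so that the macroscopic equation becomes a Stefan problem; see Spohn and Yau \cite{SY}. A related prediction concerns a system between two reservoirs that favour different phases. The stationary current should obey Fick's law, and the density should jump across a flat interface. Statements of this kind are known for gradient Ginzburg--Landau dynamics \cite{Re,DOP} and for mesoscopic equations with Kac interaction \cite{DPT}. To our knowledge both predictions have remained open for the Kawasaki dynamics of the Ising model.

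The obstruction is that the non-gradient method relies on a spectral gap of order $L^{-2}$ for the conservative dynamics in a cube of side $L$, uniformly in the number of particles \cite{LY}. This estimate is false when phases coexist \cite{CCM}.

\subsection*{Our contribution and difficulties}
We prove both predictions for the two-dimensional Ising model at every temperature (Corollary \ref{cor:ising}). They follow from a hydrodynamic limit (Theorem \ref{thm:hydro}) and a hydrostatic limit (Theorem \ref{thm:fick}), valid in any dimension $d\ge2$ under a hypothesis on almost every chemical potential.

One step of our proof is close to an idea of Bernardin, Gon\c calves and Mangi \cite[Appendix D]{BGM}. To prove the sector condition behind their non-reversible maximal inequality, they bypass the spectral gap of the conservative dynamics. They start from the Poincar\'e inequality for the non-conservative gradient, and write the derivative at a site as a derivative at the reservoir plus an exchange with the reservoir. We use a similar device in the bulk, where there is no reservoir, by letting a sparse set of lattice sites play its role. A finite set is not a perfect reservoir and leaves a remainder. This remainder has half the size of the original term, and it can be passed on to a fresh set. Summing the series gives Varadhan's characterization of closed forms at a \emph{single} chemical potential, from the Glauber gap at that chemical potential alone (Theorem \ref{thm:closed}).

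Two further difficulties arise. First, the slope of the microscopic closed form must be identified with the gradient of the chemical potential, again without a conservative gap. We do this with an exact telescoping identity on sites whose neighbourhood is empty. Second, the coexistence region may have positive volume, and there we have no mixing at all. We show that the decay of the free energy outside this region already accounts for the whole entropy production. Hence the current inside it vanishes.

\subsection*{Related works}
Boundary driven gradient lattice gases were treated in \cite{ELS1,ELS2}, and a one-dimensional non-gradient model with product equilibrium measures in \cite{KLO}. We know of no earlier proof of Fick's law for non-gradient Kawasaki dynamics with interacting equilibrium measures in $d\ge2$, even at high temperature. The results of \cite{FUY} and the more recent \cite{FGW,GZ} concern Bernoulli measures. Several of our tools are adapted from earlier work: the moving particle lemma \cite{SY,Q06}, Varadhan's cutoff of a closed form by conditional expectations \cite{V}, the comparison of dissipations \cite{SaSe,FS}, and monotonicity in $\cH^{-1}$ \cite{Br}.

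\subsection*{Outline of the article}
Section \ref{sec:results} contains the model and the results. Sections \ref{sec:hydro} and \ref{sec:static} prove the hydrodynamic and hydrostatic limits. The appendices contain the moving particle lemma, the Poincar\'e inequality obtained from reservoirs, and the proof of Theorem \ref{thm:closed}.

\section*{Notations}

\subsection*{Function spaces}
Fix $d\ge2$ and $T>0$. Let $\Omega=(0,1)\times\mathbb T^{d-1}$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\Omega)$. The space $\cH^1_0$ is the completion of $C_c^\infty(\Omega)$ for $\|\nabla G\|_2$, and $\cH^{-1}$ is its dual. The set $\cM$ of measurable $\rho:\Omega\to[0,1]$ is compact for the weak topology, which agrees on $\cM$ with that of $\cH^{-1}$. A \emph{cylinder functional} $\cG$ is a $C^1$ function of finitely many $\langle\rho,G\rangle$ with $G\in C_c^\infty(\Omega)$. Its derivative is $\cG'(\rho)\in C_c^\infty(\Omega)$.

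\subsection*{Configurations and measures}
Configurations $\eta$ take values in $\{0,1\}$. We obtain $\eta^{xy}$ by exchanging $\eta_x$ and $\eta_y$, and $\eta^x$ by flipping $\eta_x$. If $\eta_x=0$ we also write $\eta+x$ for $\eta^x$. We set $\nabla_{xy}F(\eta)=F(\eta^{xy})-F(\eta)$, and we write $\eta^b$ and $\nabla_b$ for a nearest-neighbour bond $b$. Shifts act by $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xg=g\circ\tau_x$. Lattice distances are in the maximum norm. The $\sigma$-field generated by the sites of $D$ is $\cF_D$, and $N_D=\sum_{x\in D}\eta_x$. The integral of $g$ against $\mu$ is $\mu(g)$.

\section{Kawasaki dynamics and main results}\label{sec:results}

\subsection{The microscopic model}
Let $H(\eta)=\sum_AU_A\prod_{x\in A}\eta_x$, where $A\subset\Z^d$ has at least two sites and diameter at most $R$. The inverse temperature is included in $U$. The jump rate $c_b(\eta)>0$ depends on the sites within distance $R$ of $b$ and satisfies
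\[
c_b(\eta)e^{-H(\eta)}=c_b(\eta^b)e^{-H(\eta^b)}.
\]
Both $U$ and $c$ are invariant under translations and under the symmetries of the cube. An example is $c_b=e^{-\nabla_bH/2}$.

The system lives on $\Lambda_n=\{1,\dots,n\}\times(\Z/n\Z)^{d-1}$, and configurations are extended by zero outside this slab. Fix chemical potentials $\lambda_\ell,\lambda_r\in\R$. On the face $\{x_1=1\}$ let
\[
c_x(\eta)=\exp\big\{-\tfrac12[H(\eta^x)-H(\eta)-\lambda_\ell(1-2\eta_x)]\big\},
\]
and define $c_x$ in the same way on $\{x_1=n\}$ with $\lambda_r$. The generator is
\[
\mathcal L_nF=n^2\sum_{b\subset\Lambda_n}c_b\nabla_bF+n^2\sum_{x_1\in\{1,n\}}c_x\,[F(\eta^x)-F(\eta)].
\]
The chain is irreducible. We denote by $\mu_t^n$ its law at time $t$, and by $\mu^n_{ss}$ its stationary state. The empirical density $\rho^n\in\cM$ equals $\eta_x$ on the cell $x/n+(-1/n,0]^d$. The mean current per bond, multiplied by $n$, is
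\[
\cJ_n(\mu)=\frac{n^{2-d}}{n-1}\sum_{x:\,x_1<n}\mu\big(c_{x,x+e_1}(\eta_x-\eta_{x+e_1})\big).
\]

\subsection{Free energy and conductivity}
Let $p(\lambda)$ be the pressure at chemical potential $\lambda$. We use three classical facts \cite{Ge,GR}. The function $p$ is strictly convex. The density of a translation invariant Gibbs measure at $\lambda$ is a subgradient of $p$ at $\lambda$. For $G\in C(\overline\Omega)$,
\begin{equation}\label{eq:pressure}
\lim_{n\to\infty} n^{-d}\log\sum_\eta e^{-H(\eta)+\sum_xG(x/n)\eta_x}=\int_\Omega p(G(u))\,du .
\end{equation}
The free energy is $\sff(\rho)=\sup_\lambda\{\lambda\rho-p(\lambda)\}$. Its derivative $\lambda(\rho)$ is a continuous nondecreasing map from $[0,1]$ onto $[-\infty,\infty]$. It is constant on each interval of phase coexistence.

\begin{definition}\label{def:regular}
A value $\lambda\in\R$ is \emph{regular} if there is a unique Gibbs measure $\nu_\lambda$, and if there are a constant $C_0$ and arbitrarily large cubes $\Lambda$ such that
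\begin{equation}\label{eq:glauber}
\operatorname{Var}_{\nu}(F)\le C_0\sum_{x\in\Lambda}\nu\big((1-\eta_x)[F(\eta+x)-F(\eta)]^2\big)
\end{equation}
for every $F$ and every Gibbs measure $\nu$ in $\Lambda$ at $\lambda$, with any boundary condition.
\end{definition}

Our only hypothesis is the following. The constant $C_0$ may depend on $\lambda$.
\begin{equation}\tag{A}
\text{There is a Borel set $\cR$ of regular values whose complement has Lebesgue measure zero.}
\end{equation}

Let $\nu$ be a translation invariant Gibbs measure. A \emph{form} is a family $\xi_{x,x+e_i}=\tau_x\xi_{0,e_i}$ in $L^2(\nu)$. Forms carry the scalar product
\[
(\xi,\xi')=\frac12\sum_{i=1}^d\nu\big(c_{0,e_i}\,\xi_{0,e_i}\,\xi'_{0,e_i}\big).
\]
A form is \emph{closed} if, almost surely, its sum along every finite closed path of nearest-neighbour exchanges vanishes. In that case $\xi_{xy}(\eta)$ denotes its sum along any path from $\eta$ to $\eta^{xy}$. The \emph{exact} forms $(\rd g)_b=\sum_x\nabla_b\tau_xg$, with $g$ local, are closed. So are the forms $\zeta^a_{xy}=a\cdot(y-x)(\eta_x-\eta_y)$, $a\in\R^d$. By symmetry, for $\lambda\in\cR$ and $\nu=\nu_\lambda$ there is a number $\sigma(\lambda)$ such that
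\begin{equation}\label{eq:sigma}
\sigma(\lambda)\;a\cdot a=\inf_{g}\,(\zeta^a+\rd g,\zeta^a+\rd g).
\end{equation}
This is the variational form of the Green--Kubo conductivity \cite{SY,VY}. It is upper semicontinuous on $\cR$, and $g=0$ gives $\sigma(\lambda)\le Ce^{-|\lambda|}$.

\begin{theorem}[Closed forms]\label{thm:closed}
Let $\lambda$ be regular. Then $\sigma(\lambda)>0$. For every closed form $\xi$ there is a unique $a\in\R^d$, called its slope, such that $\|\xi_{0x}-\zeta^a_{0x}\|_{L^2(\nu_\lambda)}=o(|x|)$. Moreover, $\xi-\zeta^a$ is a limit of exact forms.
\end{theorem}

\subsection{Hydrodynamic and hydrostatic equations}
Set
\[
K(\lambda)=\int_{-\infty}^\lambda\sigma(s)\,ds,\qquad \Phi(\rho)=K(\lambda(\rho)),\qquad \bar K(u)=(1-u_1)K(\lambda_\ell)+u_1K(\lambda_r).
\]
The function $K$ is bounded, Lipschitz and strictly increasing. Thus $\Phi$ is nondecreasing, and is constant exactly on the coexistence intervals.

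\begin{definition}\label{def:weak}
A path $\rho\in C([0,T],\cM)$ is a weak solution of
\begin{equation}\label{eq:stefan}
\partial_t\rho=\Delta\Phi(\rho),\qquad \lambda(\rho)|_{u_1=0}=\lambda_\ell,\qquad\lambda(\rho)|_{u_1=1}=\lambda_r,
\end{equation}
if $\Phi(\rho)-\bar K\in L^2([0,T],\cH^1_0)$ and the equation holds in the sense of distributions.
\end{definition}

There is at most one weak solution with given $\rho_0$. Indeed, two solutions satisfy
\[
\tfrac12\tfrac{d}{dt}\|\rho-\rho'\|_{\cH^{-1}}^2=-\langle\Phi(\rho)-\Phi(\rho'),\rho-\rho'\rangle\le0 .
\]
Existence is part of Theorem \ref{thm:hydro}. For $\lambda_\ell\ne\lambda_r$ the stationary profiles are
\[
\lambda_{ss}=K^{-1}\circ\bar K,\qquad\rho_{ss}=p'(\lambda_{ss}).
\]
Since $K$ is Lipschitz, $\lambda_{ss}(u)\in\cR$ for almost every $u$, and $\rho_{ss}$ is defined almost everywhere.

\subsection{Hydrodynamic and hydrostatic limits}

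\begin{definition}
The laws $\mu^n_0$ are in \emph{local equilibrium} with profile $\rho_0\in\cM$ if $\rho^n\to\rho_0$ in probability and $n^{-d}\mu_0^n(\log\mu_0^n+H)\to\int_\Omega\sff(\rho_0)\,du$.
\end{definition}

An example is the local Gibbs state with weights as in \eqref{eq:pressure}, if $p$ is differentiable at $G(u)$ for almost every $u$. Then $\rho_0=p'(G)$.

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Assume {\rm(A)}, and let $\mu_0^n$ be in local equilibrium with profile $\rho_0$. Then \eqref{eq:stefan} has a unique weak solution starting from $\rho_0$. For every $t\le T$, $\rho^n$ converges to $\rho_t$ in probability under $\mu^n_t$.
\end{theorem}

\begin{theorem}[Hydrostatic limit and Fick's law]\label{thm:fick}
Assume {\rm(A)} and $\lambda_\ell\neq\lambda_r$. Then $\rho^n\to\rho_{ss}$ in probability under $\mu^n_{ss}$, and
\[
\lim_{n\to\infty}\cJ_n(\mu^n_{ss})=\int_{\lambda_r}^{\lambda_\ell}\sigma(\lambda)\,d\lambda .
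\]
For every local $g$ and $G\in C_c(\Omega)$, we have $n^{-d}\sum_xG(x/n)\mu^n_{ss}(\tau_xg)\to\int_\Omega G(u)\,\nu_{\lambda_{ss}(u)}(g)\,du$.
\end{theorem}

The Ising lattice gas has $H=-\beta\sum_{\{x,y\}}\eta_x\eta_y$, the sum being over bonds. In $d=2$ zero magnetic field corresponds to $\lambda_c=-2\beta$. The critical point is $\beta_c=2\log(1+\sqrt2)$. For $\beta>\beta_c$ the two phases at $\lambda_c$ have densities $\rho_-<\rho_+$.

\begin{corollary}\label{cor:ising}
Theorems \ref{thm:hydro} and \ref{thm:fick} hold for the two-dimensional Ising lattice gas at every $\beta>0$. If $\beta>\beta_c$, then $\Phi$ is constant on $[\rho_-,\rho_+]$, so that \eqref{eq:stefan} is a two-phase Stefan problem. If moreover $\lambda_\ell>\lambda_c>\lambda_r$, then $\rho_{ss}$ jumps from $\rho_+$ to $\rho_-$ across the line
\[
u_1=\int_{\lambda_c}^{\lambda_\ell}\sigma\Big/\int_{\lambda_r}^{\lambda_\ell}\sigma .
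\]
\end{corollary}

\begin{proof}
At any temperature and any nonzero field, the planar Ising model has a unique Gibbs measure. It is also strongly mixing on all squares whose side is a multiple of some $L_0$ (Schonmann and Shlosman \cite{SS}, building on \cite{MOS}). Strong mixing on these squares implies that the Glauber spectral gap is bounded below, uniformly in the square and in the boundary condition \cite{MO}. This is \eqref{eq:glauber}. So (A) holds with $\cR=\R\setminus\{\lambda_c\}$.
\end{proof}

\begin{remark}
Hypothesis (A) also holds at high temperature in every dimension. We do not verify it for the low-temperature Ising model in $d\ge3$. Theorem \ref{thm:hydro} requires initial local equilibrium. Both theorems use the detailed balance of each reservoir; reservoirs without it may behave differently \cite{CGGV}.
\end{remark}

\section{Hydrodynamic limit}\label{sec:hydro}

Throughout this section, either $\mu_0^n$ is in local equilibrium or $\mu_0^n=\mu^n_{ss}$. Both theorems will follow from the next statement.

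\begin{proposition}\label{prop:main}
Every subsequence has a further subsequence along which the law of $\rho^n$ under $\mu^n_t$ converges, for each $t\le T$, to a law $\PP_t$ with the following properties. The function $\Phi(\rho)-\bar K$ belongs to $L^2(dt\,\PP_t(d\rho);\cH_0^1)$. For every $\cG:\cH^{-1}\to\R$ with Lipschitz derivative,
\begin{equation}\label{eq:main}
\PP_t(\cG)-\PP_0(\cG)=-\int_0^t\PP_s\big(\langle\nabla\Phi(\rho),\nabla\cG'(\rho)\rangle\big)\,ds .
\end{equation}
Moreover, $\int_0^T\cJ_n(\mu^n_t)\,dt\to T[K(\lambda_\ell)-K(\lambda_r)]$.
\end{proposition}

\subsection{Entropy balance}
Write $\mu=\mu^n_t$ and $f=\mu e^H$. For $b$ a bond or a site of one of the two faces, let $q_b=c_b\mu$. The entropy production is
\[
\cD_n(\mu)=\frac{n^{2-d}}2\sum_{b,\eta}\big(q_b(\eta^b)-q_b(\eta)\big)\log\frac{q_b(\eta^b)}{q_b(\eta)} .
\]
Let $\bar\lambda(u)=(1-u_1)\lambda_\ell+u_1\lambda_r$, and let $\bar\lambda_x$ be its value at $u_1=(x_1-1)/(n-1)$. Set $h_n(\mu)=n^{-d}\mu(\log\mu+H-\sum_x\bar\lambda_x\eta_x)$. Differentiating in time and using detailed balance, we get
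\begin{equation}\label{eq:balance}
h_n(\mu^n_T)-h_n(\mu^n_0)=\int_0^T\big\{-\cD_n(\mu_t^n)+(\lambda_\ell-\lambda_r)\cJ_n(\mu^n_t)\big\}\,dt .
\end{equation}

From now on $b$ is a bond. Define the signed measures $\alpha_{xy}=n\,e^{-H}\nabla_{xy}f$. Detailed balance gives $c_b\alpha_b=n\nabla_bq_b$. Consequently
\begin{equation}\label{eq:ibp}
n\,\mu(c_bw)=-\tfrac12\alpha_b(c_bw)\qquad\text{if } w(\eta^b)=-w(\eta).
\end{equation}
The inequality $2(s-s')^2\le(s+s')(s-s')\log(s/s')$ and the Cauchy--Schwarz inequality give, for any functions $w_b$,
\begin{equation}\label{eq:cs}
\Big(\frac1{2n^d}\sum_b\alpha_b(c_bw_b)\Big)^2\le\cD_n(\mu)\;\frac1{2n^d}\sum_{b,\eta}\frac{q_b(\eta)+q_b(\eta^b)}2\,w_b(\eta)^2 .
\end{equation}
In particular $|\cJ_n|\le C\sqrt{\cD_n}$. Since $|h_n|\le C$, \eqref{eq:balance} yields
\begin{equation}\label{eq:diss}
\int_0^T\cD_n(\mu^n_t)\,dt\le C .
\end{equation}

We also need the quantities
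\[
\cE_{xy}=\sum_\eta e^{-H}\big(\nabla_{xy}\sqrt f\big)^2,\qquad 
\cE^\ell_x=\sum_{\eta:\,\eta_x=0}e^{-H}\Big(\sqrt{f(\eta+x)}-e^{\lambda_\ell/2}\sqrt{f(\eta)}\Big)^2 .
\]
As $4(\sqrt s-\sqrt{s'})^2\le(s-s')\log(s/s')$, we have $\sum_b\cE_b+\sum_{x_1=1}\cE_x^\ell\le Cn^{d-2}\cD_n$. Let $x^0$ be the projection of $x$ on the left face. A flip at $x$ is an exchange of $x$ and $x^0$, followed by a flip at $x^0$ and a second exchange. Hence $\cE^\ell_x\le C(\cE^\ell_{x^0}+\cE_{xx^0})$. Lemma \ref{lem:mpl} now gives
\begin{equation}\label{eq:long}
n^{-d}\sum_x\cE_{x,x+y}\le C\frac{|y|^2}{n^2}\,\cD_n,\qquad n^{-d}\sum_{x_1\le\varepsilon n}\cE^\ell_x\le C\Big(\varepsilon^2+\frac\varepsilon n\Big)\cD_n .
\end{equation}
The same bound holds at the right face.

\subsection{Local equilibrium}
Let $A_x=\eta_xe^{H(\eta)-H(\eta^x)}$ and $B_x=1-\eta_x$. Note that $A_x+B_x\ge c>0$. Let $\sa^n$ be the step function built from $A_x$, and let $\pi^n=(\rho^n,\sa^n)$. This pair takes values in a weakly compact set. A \emph{test function} is a continuous function $\phi(t,\pi,u,\eta)$ that is local in $\eta$. It is \emph{macroscopic} if it does not depend on $\eta$. With $\phi_x=\phi(t,\pi^n,x/n,\tau_x\eta)$, set
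\[
\MM^n(\phi)=\int_0^Tn^{-d}\sum_x\mu^n_t(\phi_x)\,dt,\qquad
\mathbb A^n_i(\phi)=\int_0^Tn^{-d}\sum_{x}\alpha_{x,x+e_i}(\phi_x)\,dt,
\]
where the second sum is restricted to bonds of $\Lambda_n$. By \eqref{eq:cs} and \eqref{eq:diss}, the measures $\mathbb A^n_i$ have bounded total variation. We pass to a subsequence along which $\MM^n\to\MM$ and $\mathbb A^n_i\to\mathbb A_i$.

Write $z=(t,\pi,u)$, $\pi=(\rho,\sa)$ and $\sfb=1-\rho$. Disintegrate $\MM=\fm(dz)\,\MM_z(d\eta)$. Under $\fm$ the point $u$ is uniform and independent of $(t,\pi)$. By construction, for almost every $z$ the measure $\MM_z$ is translation invariant, $\MM_z(A_0)=\sa(u)$ and $\MM_z(B_0)=\sfb(u)$. Changing a bounded number of sites changes $\pi^n$ by $O(n^{-d})$ in $L^1$. We use this below without comment.

\begin{lemma}\label{lem:le}
Let $\theta=\sa/(\sa+\sfb)$. For almost every $z$, $\MM_z$ is a Gibbs measure at chemical potential $\lambda(\rho(u))$, and $\theta=e^{\lambda(\rho)}/(1+e^{\lambda(\rho)})$. The values $-\infty$ and $+\infty$ correspond to the empty and the full configuration. Moreover $\nabla\theta\in L^2(\fm)$, and the traces of $\theta$ on the two faces correspond to $\lambda_\ell$ and $\lambda_r$.
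\end{lemma}

\begin{proof}
Let $\phi$ be a test function with compact support in $u$ that does not depend on $\eta_0$. For $y\neq x$,
\[
\mu\big(\phi_x(A_xB_y-B_xA_y)\big)=\sum_{\eta:\,\eta_x=\eta_y=0}e^{-H(\eta)}\big[(f\phi_x)(\eta+x)-(f\phi_x)(\eta+y)\big].
\]
Unless $y-x$ lies in a fixed finite set, the values of $\phi_x$ at $\eta$, $\eta+x$ and $\eta+y$ differ by $o(1)$. The right-hand side is then at most $C\cE_{xy}^{1/2}\mu(\phi_x^2)^{1/2}+o(1)$ in absolute value. Average over $x$ and $t$, and over $(y-x)/n$ with a smooth density concentrated near a small vector $v$. Use \eqref{eq:long}, let $n\to\infty$, and then let the density shrink to $v$. We obtain
\begin{equation}\label{eq:two}
\Big|\int\phi\,\big[A_0\,\sfb(u+v)-B_0\,\sa(u+v)\big]\,d\MM\Big|\le C|v|\,\|\phi\|_{L^2(\MM)} .
\end{equation}
For $v=0$ this is the single-site DLR equation for $\MM_z$, with activity $\sa(u)/\sfb(u)$. So $\MM_z$ is a translation invariant Gibbs measure with this activity and with density $\rho(u)$. Therefore the activity equals $e^{\lambda(\rho(u))}$.

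For macroscopic $\phi$, the bracket in \eqref{eq:two} may be replaced by $\sa(u)\sfb(u+v)-\sfb(u)\sa(u+v)$. This equals $\theta(u)-\theta(u+v)$ times a factor bounded above and below. The difference quotients of $\theta$ are thus bounded in $L^2(\fm)$, and $\nabla\theta\in L^2(\fm)$.

Finally, repeat the computation with $A_y$ and $B_y$ replaced by $e^{\lambda_\ell}$ and $1$. The second bound in \eqref{eq:long} gives $\int_{u_1<\varepsilon}(\sa-e^{\lambda_\ell}\sfb)^2\,d\fm\le C\varepsilon^2$. This identifies the left trace. The right trace is identified in the same way.
\end{proof}

In particular $\sa$ is a function of $\rho$. We drop it and write $z=(t,\rho,u)$. Let $(\cdot,\cdot)_z$ be the scalar product of forms under $\MM_z$.

\subsection{Characterization of limit points}

\begin{lemma}\label{lem:form}
We have $\mathbb A_i=\xi_{0,e_i}\,\MM$, where for almost every $z$ the form $\xi=\xi(z,\cdot)$ is closed and orthogonal to all exact forms. Moreover
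\begin{equation}\label{eq:lsc}
\int(\xi,\xi)_z\,d\fm\le\liminf_{n\to\infty}\int_0^T\cD_n(\mu^n_t)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Since $n^{-d}\sum_{b,\eta}|\nabla_bq_b|\le Cn^{-1}\sqrt{\cD_n}$, the limit of \eqref{eq:cs} reads
\[
\Big(\frac12\sum_i\mathbb A_i(c_{0,e_i}\phi^i)\Big)^2\le\liminf_n\int_0^T\cD_n\,dt\;\cdot\;\frac12\sum_i\MM\big(c_{0,e_i}(\phi^i)^2\big)
\]
for all test functions $\phi^1,\dots,\phi^d$. The Riesz theorem gives the densities $\xi_{0,e_i}$ and the bound \eqref{eq:lsc}.

Fix bonds $b_1,\dots,b_m$. Let $\Pi_j$ be the composition of the first $j$ exchanges, and let $\Pi_0$ be the identity. Then
\begin{equation}\label{eq:path}
n\,e^{-H(\eta)}\big[f(\Pi_m\eta)-f(\eta)\big]=\sum_{j=1}^m\alpha_{b_j}(\Pi_{j-1}\eta)\,e^{H(\Pi_{j-1}\eta)-H(\eta)} .
\end{equation}
Average this identity over translations and time. Because $\MM_z$ is Gibbs, the $j$-th term converges to $(\xi_{b_j}\circ\Pi_{j-1})\,\MM$. The left-hand side vanishes on the local event $\{\Pi_m\eta=\eta\}$, so $\xi$ is closed.

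Now let $g$ be local. Let $\phi(t,\rho,u)$ be smooth, cylindrical in $\rho$, and compactly supported in $(0,T)\times\Omega$. Set $F_t=n^{-d-1}\sum_x\phi_x\,\tau_xg$. One exchange changes each $\phi_x$ by $O(n^{-d-1})$. Hence
\[
\nabla_{x,x+e_i}F_t=n^{-d-1}\big[\phi_x\,\tau_x(\rd g)_{0,e_i}+O(1/n)\big].
\]
Also $\partial_tF_t=O(1/n)$, and for large $n$ the reservoirs do not act on $F_t$. We have $\int_0^T\mu^n_t(\partial_tF_t+\mathcal L_nF_t)\,dt=0$. By \eqref{eq:ibp}, the limit of this identity is $\int\phi\,(\xi,\rd g)_z\,d\fm=0$. Since $\phi$ and $g$ are arbitrary, $\xi$ is orthogonal to exact forms for almost every $z$.
\end{proof}

Define the macroscopic current $J\in L^2(\fm)$ by $J_i(z)=-(\xi,\zeta^{e_i})_z$. By \eqref{eq:ibp},
\begin{equation}\label{eq:Jn}
\int_0^T\cJ_n(\mu^n_t)\,dt\longrightarrow\int J_1\,d\fm .
\end{equation}

\begin{lemma}\label{lem:cont}
Along a further subsequence, the law of $\rho^n$ under $\mu_t^n$ converges for each $t$ to some $\PP_t$, and $\fm=dt\,\PP_t(d\rho)\,du$. For every $\cG:\cH^{-1}\to\R$ with Lipschitz derivative,
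\begin{equation}\label{eq:cont}
\PP_t(\cG)-\PP_0(\cG)=\int_0^t\PP_s\big(\langle J,\nabla\cG'(\rho)\rangle\big)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
First let $\cG$ be a cylinder functional. Then
\[
\nabla_{x,x+e_i}\cG(\rho^n)=n^{-d-1}\big[\partial_i\cG'(\rho^n)(x/n)\,(\eta_x-\eta_{x+e_i})+o(1)\big].
\]
By \eqref{eq:ibp}, \eqref{eq:cs} and \eqref{eq:diss}, the functions $t\mapsto\mu^n_t(\cG)$ are uniformly H\"older continuous. This gives the subsequence, and \eqref{eq:cont} follows in the limit.

For general $\cG$, take a sequence $G_j\in C_c^\infty(\Omega)$ dense in $\cH_0^1$. Let $P_m$ be the orthogonal projection of $\cH^{-1}$ on the span of $\Delta G_1,\dots,\Delta G_m$. The functionals $\cG\circ P_m$ are cylindrical. They converge boundedly on $\cM$ to $\cG$, and their derivatives converge boundedly to $\cG'$ in $\cH^1_0$.
\end{proof}

\subsection{Identification of the slope}
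Let $k=R+1$ and fix a direction $e_i$. A site is \emph{free} if all other sites within distance $R$ of it are empty. A \emph{sparse line} is a set $x+k\Z e_i$, and its \emph{environment} consists of the variables off the line. The environment determines which sites of the line are free. Exchanging two free sites of the line does not change $H$. Given the environment, under a Gibbs measure the free sites of the line are independent Bernoulli variables of mean $\theta=e^\lambda/(1+e^\lambda)$.

A \emph{gap} of length $m$ is a pair $(s,s')$ of consecutive free sites of a sparse line, with $s'=s+mke_i$. It \emph{covers} the $m$ sites $s,s+ke_i,\dots,s'-ke_i$. Let $\mathcal B_m$ be the event that $(0,mke_i)$ is a gap. For a closed form under a Gibbs measure $\nu$, set
\begin{equation}\label{eq:S}
S^M_i(\xi)=\frac1{2k}\sum_{m\le M}\nu\big(\1_{\mathcal B_m}\,\xi_{0,mke_i}\,(\eta_0-\eta_{mke_i})\big).
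\end{equation}
Lemma \ref{lem:S} shows that, at a regular $\lambda$, $S_i^M(\xi)\to\theta(1-\theta)a_i$ as $M\to\infty$, where $a$ is the slope of $\xi$.

Call $z$ \emph{good} if $\lambda(\rho(u))\in\cR$. Let $\mathsf G$ be the set of good points.

\begin{lemma}\label{lem:slope}
Almost everywhere on $\mathsf G$, the slope of $\xi$ is $\nabla\lambda:=\nabla\theta/(\theta(1-\theta))$, and
\begin{equation}\label{eq:good}
J=-\sigma(\lambda)\nabla\lambda,\qquad(\xi,\xi)_z=\sigma(\lambda)\,\nabla\lambda\cdot\nabla\lambda .
\end{equation}
Almost everywhere outside $\mathsf G$, $\nabla\theta=0$.
\end{lemma}

\begin{proof}
The gradient of a Sobolev function vanishes almost everywhere on the preimage of a null set \cite[Theorem 6.19]{LL}. Together with (A), this gives the last claim.

Fix a small cube $W$ with closure in $\Omega$, and consider only gaps contained in $nW$. On each sparse line in $nW$, define $\tilde\eta_x\in[0,1]$ by linear interpolation between the values of $\eta$ at consecutive free sites. Take it constant before the first free site and after the last one, and equal to zero if there is none. Then $\tilde\eta_{x+ke_i}-\tilde\eta_x=(\eta_{s'}-\eta_s)/m$ if $x$ is covered by a gap $(s,s')$ of length $m$. Otherwise this difference vanishes.

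Along a subsequence, $\int_0^T n^{-d}\sum_x\mu^n_t(\phi_x\tilde\eta_x)\,dt\to\int\phi\,\tilde\theta\,d\fm$ for some $\tilde\theta\in[0,1]$ and all macroscopic $\phi$ supported in $W$. Let $p_M(z)$ be the $\MM_z$-probability that the origin is not covered by a gap of length at most $M$. This event is local. On its complement, $\tilde\eta$ is a local function with conditional mean $\theta$. Hence $|\tilde\theta-\theta|\le p_M$. If $\theta<1$, the conditional probability that a site is free is bounded below, so $p_M\to0$. Thus $\tilde\theta=\theta$ on $\{\theta<1\}$.

Let $\phi$ be smooth, cylindrical in $\rho$, and supported in $W$. Let $\bar\phi_{ss'}$ be the mean of $\phi_x$ over the sites covered by $(s,s')$. Summation by parts gives
\[
-k\,n^{-d}\sum_x(\partial_i\phi)_x\,\tilde\eta_x=n^{1-d}\sum_{\text{gaps}}\bar\phi_{ss'}(\eta_{s'}-\eta_s)+O(1/n).
\]
Take the $\mu$-expectation, and exchange $s$ and $s'$ in one half of each term. This preserves $H$ and the gap. It changes $\bar\phi_{ss'}$ by $O(n^{-d})$, for a total error $O(n^{1-d})=o(1)$. Up to $o(1)$, the expectation of the right-hand side is therefore
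\begin{equation}\label{eq:gaps}
\frac1{2n^d}\sum_{s,s'}\alpha_{ss'}\big(\1_{\{(s,s')\text{ is a gap}\}}\,\bar\phi_{ss'}\,(\eta_s-\eta_{s'})\big).
\end{equation}
By \eqref{eq:path}, after integration in time the gaps of length at most $M$ contribute $k\int\phi\,S_i^M(\xi)\,d\fm$ in the limit.

For the longer gaps, we apply Lemma \ref{lem:mpl}(i) with the environment fixed. Distinct gaps use distinct pairs $(x,x+ke_i)$, so
\[
\sum_{\eta}e^{-H}\sum_{\text{gaps}}\frac1m\big(\nabla_{ss'}\sqrt f\big)^2\le C\sum_x\cE_{x,x+ke_i}\le Cn^{d-2}\cD_n .
\]
Also, $m\bar\phi_{ss'}^2$ is at most the sum of $\phi_x^2$ over the covered sites. By the Cauchy--Schwarz inequality, the long gaps contribute at most $C\|\phi\sqrt{p_M}\|_{L^2(\fm)}$ in the limit. We have proved that
\[
\Big|\int\tilde\theta\,\partial_i\phi\,d\fm+\int\phi\,S_i^M(\xi)\,d\fm\Big|\le C\|\phi\sqrt{p_M}\|_{L^2(\fm)} .
\]
Hence $\partial_i\tilde\theta\in L^2$, and $|\partial_i\tilde\theta-S_i^M(\xi)|\le\sqrt{p_M}\,g_M$ for some $g_M$ with $\|g_M\|_{L^2}\le C$. So $S_i^M(\xi)\to\partial_i\tilde\theta$ in $L^1$ on $\{\theta<1\}$.

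Both $\theta$ and $\tilde\theta$ are absolutely continuous on almost every line in direction $e_i$. Their derivatives therefore agree almost everywhere on $\{\theta=\tilde\theta\}\supset\mathsf G$. By Lemma \ref{lem:S}, $\partial_i\theta=\theta(1-\theta)a_i$ on $\mathsf G$, where $a$ is the slope of $\xi$.

By Theorem \ref{thm:closed} and Lemma \ref{lem:form}, $\xi$ is the projection of $\zeta^a$ on the orthogonal complement of the exact forms. Now \eqref{eq:good} follows from \eqref{eq:sigma} by polarization.
\end{proof}

\subsection{The current in the coexistence region}
Let $\mathfrak F(\rho)=\int_\Omega[\sff(\rho)-\bar\lambda\rho]\,du$.

\begin{lemma}\label{lem:chain}
We have
\[
\PP_T(\mathfrak F)-\PP_0(\mathfrak F)=-\int_{\mathsf G}(\xi,\xi)_z\,d\fm+(\lambda_\ell-\lambda_r)\int J_1\,d\fm .
\]
\end{lemma}

\begin{proof}
Fix $M>|\lambda_\ell|+|\lambda_r|$. For $\varepsilon>0$ let
\[
\cG_\varepsilon(\rho)=\sup\Big\{\langle\rho,\psi-\bar\lambda\rangle-\int_\Omega p(\psi)\,du-\frac\varepsilon2\|\nabla\psi\|_2^2\;:\;\psi\in\bar\lambda+\cH^1_0,\ |\psi|\le M\Big\}.
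\]
This is the Legendre transform of a strongly convex function on $\cH^1_0$. So it has a Lipschitz derivative $\psi_\varepsilon-\bar\lambda$, where $\psi_\varepsilon$ is the maximizer. As $\varepsilon\downarrow0$, for $\rho\in\cM$ it increases to $\mathfrak F_M(\rho)$. Here $\mathfrak F_M$ is defined as $\mathfrak F$, with $\sff$ replaced by $\sup_{|\lambda|\le M}\{\lambda\rho-p(\lambda)\}$.

Since $p$ is strictly convex, the unique maximizer of $\langle\rho,\psi\rangle-\int p(\psi)$ over $|\psi|\le M$ is $\psi_0=(\lambda(\rho)\wedge M)\vee(-M)$. This is a Lipschitz function of $\theta$. By Lemma \ref{lem:le}, $\psi_0\in\bar\lambda+\cH^1_0$ for almost every $(t,\rho)$, and $\nabla\psi_0\in L^2(\fm)$. Comparing $\psi_\varepsilon$ with $\psi_0$ gives $\|\nabla\psi_\varepsilon\|_2\le\|\nabla\psi_0\|_2$. It also shows that every weak limit of $\psi_\varepsilon$ is a maximizer of the unpenalized problem, and so equals $\psi_0$.

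Apply \eqref{eq:cont} to $\cG_\varepsilon$ and let $\varepsilon\downarrow0$. By dominated convergence and Lemma \ref{lem:slope},
\[
\PP_T(\mathfrak F_M)-\PP_0(\mathfrak F_M)=\int J\cdot\nabla(\psi_0-\bar\lambda)\,d\fm=-\int_{\mathsf G\cap\{|\lambda|<M\}}(\xi,\xi)_z\,d\fm+(\lambda_\ell-\lambda_r)\int J_1\,d\fm .
\]
Let $M\to\infty$ and use monotone convergence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We claim that
\begin{equation}\label{eq:free}
\liminf_{n\to\infty}\big[h_n(\mu^n_T)-h_n(\mu^n_0)\big]\ge\PP_T(\mathfrak F)-\PP_0(\mathfrak F).
\end{equation}
In the stationary case both sides vanish. In the case of local equilibrium, $h_n(\mu_0^n)\to\PP_0(\mathfrak F)$ by definition. For the final time, take continuous $G_1,\dots,G_m$ and let $\cG(\rho)=\max_j\{\langle\rho,G_j\rangle-\int p(G_j)\}$. The Gibbs variational inequality and \eqref{eq:pressure} give
\[
n^{-d}\mu^n_T(\log\mu^n_T+H)\ge\mu^n_T(\cG)-n^{-d}\log\sum_\eta e^{-H+n^d\cG}\ge\PP_T(\cG)-o(1).
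\]
Such functionals increase to $\int\sff(\rho)\,du$ along a dense sequence $(G_j)$. This proves \eqref{eq:free}.

Now combine \eqref{eq:lsc}, \eqref{eq:balance}, \eqref{eq:Jn}, \eqref{eq:free} and Lemma \ref{lem:chain}:
\[
\int(\xi,\xi)_z\,d\fm\le\PP_0(\mathfrak F)-\PP_T(\mathfrak F)+(\lambda_\ell-\lambda_r)\int J_1\,d\fm=\int_{\mathsf G}(\xi,\xi)_z\,d\fm .
\]
Therefore $\xi=0$, and hence $J=0$, almost everywhere outside $\mathsf G$.

Since $\sigma\le C\theta(1-\theta)$, the function $\Phi(\rho)$ is a Lipschitz function of $\theta$. By Lemma \ref{lem:le}, $\Phi(\rho)-\bar K$ lies in $\cH^1_0$, with square integrable norm. By the chain rule, $\nabla\Phi(\rho)$ equals $\sigma(\lambda)\nabla\lambda$ on $\mathsf G$ and vanishes elsewhere. Thus $J=-\nabla\Phi(\rho)$ almost everywhere. The proposition follows from \eqref{eq:cont} and \eqref{eq:Jn}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hydro}}
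Let $\bar\rho_t$ and $\bar\Phi_t$ be the means of $\rho$ and $\Phi(\rho)$ under $\PP_t$. Linear functionals in \eqref{eq:main} give $\partial_t\bar\rho=\Delta\bar\Phi$. Set
\[
V_t=\tfrac12\PP_t\big(\|\rho\|^2_{\cH^{-1}}\big)-\tfrac12\|\bar\rho_t\|^2_{\cH^{-1}} .
\]
Apply \eqref{eq:main} to $\frac12\|\rho\|^2_{\cH^{-1}}$, and subtract the corresponding identity for $\bar\rho$. Since $\bar K$ is harmonic,
\begin{equation}\label{eq:var}
V_t-V_0=-\int_0^t\!\!\int_\Omega\operatorname{Cov}_{\PP_s}\big(\Phi(\rho(u)),\rho(u)\big)\,du\,ds .
\end{equation}
The covariance is nonnegative because $\Phi$ is nondecreasing. As $V_0=0$, each $\PP_t$ is a Dirac mass. So $\bar\rho$ is a weak solution of \eqref{eq:stefan} starting from $\rho_0$. By uniqueness, the whole sequence converges. \qed

\section{Hydrostatic limit}\label{sec:static}

\begin{proof}[Proof of Theorem \ref{thm:fick}]
Take $\mu^n_0=\mu^n_{ss}$. Then $\PP_t=\PP$ does not depend on $t$. The limit of the current is the last statement of Proposition \ref{prop:main}.

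The left-hand side of \eqref{eq:var} vanishes, so the covariance vanishes for almost every $u$. Since $\Phi$ is monotone, $\Phi(\rho(u))=\bar\Phi(u)$ almost surely. Moreover $\Delta\bar\Phi=0$ and $\bar\Phi-\bar K\in\cH^1_0$, so $\bar\Phi=\bar K$. Since $K$ is strictly increasing, $\lambda(\rho(u))=\lambda_{ss}(u)$. For almost every $u$ this value is regular. Lemma \ref{lem:le} then gives $\MM_z=\nu_{\lambda_{ss}(u)}$, and in particular $\rho=\rho_{ss}$. The limit does not depend on the subsequence.
\end{proof}

\appendix

\section{The moving particle lemma}

The lemma below goes back to \cite{SY}; see also \cite{Q06}. We prove the form that we need. Let $\gamma_{xy}$ be the lattice path from $x$ to $y$ that follows the coordinate directions in order.

\begin{lemma}\label{lem:mpl}
There is an integer $C$, depending only on $H$ and $d$, with the following properties.

{\rm(i)} Let $y_j=y_0+jke_i$, $0\le j\le m$. There are bijections $\Pi_{j,l}$ of the configuration space such that, for every $F$,
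\[
|\nabla_{y_0y_m}F|\le\sum_{j=1}^m\sum_{l=1}^C|\nabla_{y_{j-1}y_j}F|\circ\Pi_{j,l}.
\]
They permute the variables at $y_0,\dots,y_m$, preserve all other variables, and change $H$ by at most $C$.

{\rm(ii)} For any $x,y$ there are bijections $\Pi_{b,l}$, which permute the variables on $\gamma_{xy}$ and change $H$ by at most $C$, such that
\[
|\nabla_{xy}F|\le\sum_{b\subset\gamma_{xy}}\sum_{l=1}^C|\nabla_bF|\circ\Pi_{b,l}.
\]
\end{lemma}

\begin{proof}
Fix the variables outside $\{y_0,\dots,y_m\}$. Up to a constant, $H=\sum_j\epsilon_j\eta_{y_j}$, where the $\epsilon_j$ belong to a fixed finite set. Say that a transposition $(p\,q)$ of $\{0,\dots,m\}$ has \emph{cost} at most $D$ if it is a product of adjacent transpositions of $[p,q]$ with two properties: each is used at most $D$ times, and every partial product changes $H$ by at most $D$. A single transposition changes $H$ by a bounded amount. So the rule
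\begin{equation}\label{eq:conj}
(p\,r)=(p\,q)(q\,r)(p\,q),\qquad p<q<r,
\end{equation}
bounds the cost of $(p\,r)$ in terms of the costs of $(p\,q)$ and $(q\,r)$.

We show, by induction on the number of distinct values of $\epsilon$ on $[p,q]$, that the cost of $(p\,q)$ is bounded in terms of this number. Mark the indices $j\in[p,q]$ with $\epsilon_j=\epsilon_p$. Strictly between two consecutive marked indices there are fewer values. By induction and \eqref{eq:conj}, the transposition of two consecutive marked indices has bounded cost.

Let $p'$ be the last marked index. Then $(p\,p')$ is a product of transpositions of consecutive marked indices, each used at most twice. Each of these preserves $H$ exactly, so the changes of energy do not accumulate. Hence $(p\,p')$ has bounded cost. There are fewer values on $[p'+1,q]$, and \eqref{eq:conj} completes the induction.

Now telescope $F$ along the factorization of $(0\,m)$. Let $\Pi_{j,l}$ be the partial product before the $l$-th use of $(j-1\;j)$, or the identity if there is no such use. It is a bijection for each choice of the fixed variables. This proves (i).

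For (ii), split $\gamma_{xy}$ into at most $d$ pieces as in (i) and at most $d$ pieces shorter than $k$, and use \eqref{eq:conj}. Finally, write each exchange at distance at most $k$ as a product of at most $2k$ nearest-neighbour exchanges.
\end{proof}

The bijections change Gibbs weights by bounded factors. Hence $\cE_{xy}\le C|x-y|\sum_{b\subset\gamma_{xy}}\cE_b$.

In the rest of the paper $\lambda$ is regular and $\nu=\nu_\lambda$. Norms and scalar products $\langle\cdot,\cdot\rangle$ are those of $L^2(\nu)$, and constants may depend on $\lambda$. The conditional probability that a site is occupied, given the others, is bounded away from $0$ and $1$.

A closed form $\xi$ has a \emph{potential} $F^\Lambda\in L^2(\nu)$ in each cube $\Lambda$. This function satisfies $\nabla_{xy}F^\Lambda=\xi_{xy}$ for $x,y\in\Lambda$. It is unique under the normalization $\nu(F^\Lambda\,|\,N_\Lambda,\cF_{\Lambda^c})=0$. Lemma \ref{lem:mpl} applied to potentials gives
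\begin{equation}\label{eq:lin}
\|\xi_{0x}\|\le C|x|\,(\xi,\xi)^{1/2}.
\end{equation}

\section{A Poincar\'e inequality from reservoirs}

Call a closed form \emph{sublinear} if $\varpi(r):=\sup_{|x|\le r}\|\xi_{0x}\|=o(r)$.

\begin{proposition}\label{prop:res}
Let $\xi$ be sublinear. Along cubes $\Lambda$ of side $L\to\infty$ that satisfy \eqref{eq:glauber},
\[
\|\nu(F^\Lambda\,|\,\cF_\Lambda)\|=o(L^{1+d/2}).
\]
\end{proposition}

\begin{proof}
Let $\cV$ be the space of local functions $\psi$ with $\nu(\psi\,|\,N_\Lambda,\cF_{\Lambda^c})=0$. For $\psi\in\cV$ set $I(\psi)=\langle\psi,F^\Lambda\rangle$. If $F$ is the potential in a larger cube, then $F-F^\Lambda$ depends only on $N_\Lambda$ and the sites outside $\Lambda$. So we also have $I(\psi)=\langle\psi,F\rangle$. Write $D_xF=(1-\eta_x)[F(\eta+x)-F(\eta)]$.

\emph{Step 1: the non-conservative gradient.} Let $\psi\in\cV$. By \eqref{eq:glauber} and the Riesz theorem, for each configuration outside $\Lambda$ there are functions $\phi_x$, $x\in\Lambda$, vanishing on $\{\eta_x=1\}$, such that
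\begin{equation}\label{eq:flow}
\nu(\psi G\,|\,\cF_{\Lambda^c})=\sum_{x\in\Lambda}\nu(\phi_xD_xG\,|\,\cF_{\Lambda^c})\quad\text{for all }G,\qquad\sum_{x\in\Lambda}\|\phi_x\|^2\le C_0\|\psi\|^2 .
\end{equation}
They depend only on the sites on which $\psi$ depends and on the sites within distance $R$ of $\Lambda$.

Let $\Psi=\sum_x\phi_x$. Taking $G=h(N_\Lambda)$ shows that $\Psi$ is conditionally orthogonal to $h(N_\Lambda+1)-h(N_\Lambda)$ for every $h$. Also $\Psi=0$ when $\Lambda$ is full. Therefore $\Psi\in\cV$. Moreover $\|\Psi\|^2\le C_0|\Lambda|\,\|\psi\|^2$.

\emph{Step 2: one reservoir.} Let $\cS$ be a set of $\kappa L^d$ sites on which $\psi$ does not depend. Assume that its sites are at distance more than $R$ from each other and from $\Lambda$. Let $r$ be the diameter of $\Lambda\cup\cS$, and let $F$ be the potential in a cube containing $\Lambda\cup\cS$. For $y\in\cS$, let $q_y$ be the conditional probability that $\eta_y=1$ given all other sites, and set
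\[
\chi_y=\frac{1-\eta_y}{1-q_y},\qquad m_y=\frac{\eta_y}{q_y}-\chi_y .
\]
These functions are bounded and $\cF_{\Lambda^c}$-measurable. Both $1-\chi_y$ and $m_y$ have conditional mean zero given the sites other than $y$. Since $\Psi$ does not depend on $\eta_y$, we have $\langle\Psi\chi_y,D_yF\rangle=\langle\Psi m_y,F\rangle$. So \eqref{eq:flow} gives
\[
\langle\psi,F\rangle=\langle\psi(1-\chi_y),F\rangle+\sum_{x\in\Lambda}\langle\phi_x\chi_y,D_xF-D_yF\rangle+\langle\Psi m_y,F\rangle .
\]
On $\{\eta_x=\eta_y=0\}$ we have $D_xF-D_yF=-\xi_{xy}(\eta+x)$. The middle term is therefore at most $C\|\psi\|L^{d/2}\varpi(r)$ in absolute value. Averaging over $y\in\cS$, we obtain
\begin{equation}\label{eq:step}
|I(\psi)-I(\psi')|\le C\|\psi\|L^{d/2}\varpi(r),\qquad\psi'=\frac1{|\cS|}\sum_{y\in\cS}\big[\psi(1-\chi_y)+\Psi m_y\big]\in\cV .
\end{equation}
The terms of $\psi'$ are orthogonal. Indeed, the term indexed by $y$ has conditional mean zero given the other sites, and the remaining terms do not depend on $\eta_y$. Thus
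\[
\|\psi'\|^2\le\frac{C(1+C_0L^d)}{\kappa L^d}\,\|\psi\|^2 .
\]
We fix an integer $\kappa$, independent of $L$, such that $\|\psi'\|\le\frac12\|\psi\|$.

\emph{Step 3: fresh reservoirs.} Choose sets $\cS_1,\cS_2,\dots$ as in Step 2, at mutual distance more than $R$, such that $\Lambda\cup\cS_j$ has diameter at most $CjL$. Let $\psi_0\in\cV$ depend only on the sites within distance $R$ of $\Lambda$. Define $\psi_j=\psi_{j-1}'$ using $\cS_j$. This is allowed, since $\psi_{j-1}$ depends only on the sites within distance $R$ of $\Lambda\cup\cS_1\cup\dots\cup\cS_{j-1}$. We have $|I(\psi_j)|\le2^{-j}\|\psi_0\|\,\|F^\Lambda\|\to0$. Summing \eqref{eq:step},
\[
|I(\psi_0)|\le C\|\psi_0\|\,L^{d/2}\sum_{j\ge1}2^{-j}\varpi(CjL)=\|\psi_0\|\;o(L^{1+d/2}),
\]
by \eqref{eq:lin} and dominated convergence.

Finally, let $\psi$ be $\cF_\Lambda$-measurable and take $\psi_0=\psi-\nu(\psi\,|\,N_\Lambda,\cF_{\Lambda^c})$. Then $\|\psi_0\|\le\|\psi\|$ and $\langle\psi,F^\Lambda\rangle=I(\psi_0)$. The proposition follows by duality.
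\end{proof}

\section{Closed forms}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
\emph{Step 1: positivity.} For $\xi=\zeta^a+\rd g$ we have $\|\xi_{0x}\|\ge c|a\cdot x|-C_g$. By \eqref{eq:lin} and $x\to\infty$, it follows that $(\xi,\xi)^{1/2}\ge c|a|$, uniformly in $g$. So $\sigma(\lambda)>0$.

\emph{Step 2: the slope.} Let $\xi$ be closed. For two empty sites $x\ne y$ set $Z(x,y)=\xi_{xy}(\eta+x)$, and let $Z(x,x)=0$. Closedness gives $Z(x,y)+Z(y,w)=Z(x,w)$. Let $v(x)$ be the first empty site in $x+\Z_+e_1$, and let $\Theta_x=Z(v(0),v(x))$. Then $\Theta_{x+y}=\Theta_x+\tau_x\Theta_y$.

The displacement $v(x)-x$ has exponential tails. By \eqref{eq:lin} and the Cauchy--Schwarz inequality, $\Theta_x\in L^1(\nu)$. The unique Gibbs measure is tail trivial, hence ergodic for each $\tau_{e_i}$. The ergodic theorem gives $\nu(|\Theta_x-a\cdot x|)=o(|x|)$, with $a_i=\nu(\Theta_{e_i})$. On $\{\eta_0=\eta_x=0\}$ we have $\Theta_x=\xi_{0x}(\eta+0)$. Adding a particle changes $\nu$ by a bounded density, and $\xi_{0x}$ changes sign under the exchange. Hence $\nu(|\xi_{0x}-\zeta^a_{0x}|)=o(|x|)$.

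To pass to $L^2$, split each $|\xi_b|$ at a level $M$ in Lemma \ref{lem:mpl}(ii). This bounds $|\xi_{0x}|/|x|$ by $CM$ plus a function whose norm tends to zero as $M\to\infty$, uniformly in $x$. So the functions $\xi_{0x}^2/|x|^2$ are uniformly integrable, and $\xi-\zeta^a$ is sublinear. The vector $a$ is clearly unique. From now on we assume that $\xi$ itself is sublinear, and we approximate it by exact forms.

\emph{Step 3: a good domain.} Let $\Lambda$ be a cube of side $L$ as in Proposition \ref{prop:res}. For $D\subset\Lambda$ set $g_D=\nu(F^\Lambda\,|\,\cF_D)$. Let $Q_x$ be the ball of radius $k=R+1$ around $x$. Let $\partial D$ be the set of sites $x$ such that $Q_x$ meets both $D$ and its complement. Put $\delta_x(D)=\|g_{D\cup Q_x}-g_D\|$. We claim that there is a set $D$, at distance more than $2k$ from $\Lambda^c$, such that
\begin{equation}\label{eq:D}
|D|\ge cL^d,\qquad|\partial D|\le CL^{d-1},\qquad\sum_{x\in\partial D}\delta_x(D)^2\le\frac{C\|g_\Lambda\|^2}{L}=o(L^{d+1}).
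\end{equation}

We grow a random set $D_t$, starting from the concentric cube of side about $L/2$. Each $x\in\partial D_t$ adds $Q_x$ to $D_t$ at rate one. We stop at the first time $t_*$ at which $D_t$ is within distance $2k$ of $\Lambda^c$. For $t_*\le t$ to occur, there must be a chain of $j=\lceil cL\rceil$ successive additions before time $t$, each within distance $2k$ of the previous one. This has probability at most $L^d(Ct)^j/j!$. Hence $E[t_*]\ge c'L$.

Each addition increases $|D_t|$ by at least one. It increases $\|g_{D_t}\|^2$ by exactly $\delta_x(D_t)^2$. Therefore
\[
E\int_0^{t_*}|\partial D_t|\,dt\le|\Lambda|,\qquad E\int_0^{t_*}\sum_{x\in\partial D_t}\delta_x(D_t)^2\,dt\le\|g_\Lambda\|^2 .
\]
It follows that some realization of $D_t$ with $t<t_*$ satisfies \eqref{eq:D}.

\emph{Step 4: averaging.} Let $b=\{x,x+e_i\}$. If $Q_x\subset D$, the exchange at $b$ has an $\cF_D$-measurable density, so $\nabla_bg_D=\nu(\xi_b\,|\,\cF_D)$. If $Q_x\cap D=\emptyset$, then $\nabla_bg_D=0$. If $x\in\partial D$, we apply the first case to $D\cup Q_x$. Since $\nabla_b$ is bounded on $L^2(\nu)$, this gives $\|\nabla_bg_D\|\le\|\xi_b\|+C\delta_x(D)$.

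Take $g=g_D/|D|$. Then
\[
(\rd g)_{0,e_i}=\frac1{|D|}\sum_x\tau_{-x}\nabla_{x,x+e_i}\,g_D .
\]
Fix $m\ge k$, and let $\epsilon_m=\|\xi_{0,e_i}-\nu(\xi_{0,e_i}\,|\,\cF_{[-m,m]^d})\|$. If $x+[-m,m]^d\subset D$, the term indexed by $x$ is within $\epsilon_m$ of $\xi_{0,e_i}$. At most $C_m|\partial D|$ other sites belong to $D\cup\partial D$. By \eqref{eq:D},
\[
\|(\rd g)_{0,e_i}-\xi_{0,e_i}\|\le\epsilon_m+\frac{C_m|\partial D|\,\|\xi_{0,e_i}\|}{|D|}+\frac{C|\partial D|^{1/2}}{|D|}\Big(\sum_{x\in\partial D}\delta_x(D)^2\Big)^{1/2}=\epsilon_m+o(1).
\]
Let $L\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:S}
If $\xi$ is closed with slope $a$, then the sums \eqref{eq:S} satisfy $\lim_{M\to\infty}S_i^M(\xi)=\theta(1-\theta)a_i$.
\end{lemma}

\begin{proof}
Let $s_j$ be the first free site in $\{lke_i:l\ge j\}$. The displacement $s_j-jke_i$ has exponential tails. By \eqref{eq:lin}, the expectations
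\[
X_j=\tfrac12\,\nu\big(\xi_{s_0s_j}(\eta_{s_0}-\eta_{s_j})\big)
\]
are well defined, and $X_1=k\lim_MS_i^M(\xi)$.

Condition on the environment of $k\Z e_i$. Let $y,w$ be free sites of this line, and let $F$ be a potential in a large cube. The exchange of $y$ and $w$ preserves the conditional law. So $\frac12\xi_{yw}(\eta_y-\eta_w)$ and $F\,(\eta_w-\eta_y)$ have the same conditional mean. The latter is additive along the line, and translation invariance gives $X_j=jX_1$.

By the definition of the slope, the exponential tails and the Cauchy--Schwarz inequality, replacing $\xi$ by $\zeta^a$ changes $X_j$ by $o(j)$. For $\zeta^a$ we have $X_j=a_i\,jk\,\theta(1-\theta)$, because distinct free sites are conditionally independent with mean $\theta$ and $\nu(s_j-s_0)=jke_i$. Divide by $jk$ and let $j\to\infty$.
\end{proof}

\end{document}
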